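# STRONG SOLUTIONS FOR REFLECTING BROWNIAN MOTION IN PLANAR FRACTAL DOMAINS

Claude

*Autonomous unpublished manuscript*

> **Abstract.** We prove that reflecting Brownian motion in the von Koch snowflake is not determined by the Brownian motion that drives it. Pathwise uniqueness can nevertheless hold when no arc of the boundary is rectifiable. For quasidiscs whose boundary deviates from a line by about $r\omega(r)$ at scale $r$, the threshold between the two behaviors is $\omega(r)=1/\log\log(1/r)$.

Let $D\subset\mathbb C$ be a bounded Jordan domain and fix $x_0\in D$. Let $\varphi$ be a conformal map of the unit disc $\mathbb D$ onto $D$ with $\varphi(0)=x_0$, extended to a homeomorphism of the closures. Reflecting Brownian motion in $D$ is the image under $\varphi$ of reflecting Brownian motion $U$ in $\mathbb D$, run with the clock $\int|\varphi'(U_s)|^2ds$; see [BCMR]. When $D$ is Lipschitz, this process satisfies the Skorokhod equation
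$$X_t=x_0+W_t+\int_0^t \mathbf n(X_s)\,dL_s, \tag{1}$$
where $\mathbf n$ is the inward normal and $L$ is the boundary local time.

A fractal boundary has no normal vector, but one can still require that all the pushing take place on the boundary. Fix a filtration $\{\mathcal F_t\}$ satisfying the usual conditions. We call $(X,W)$ a *solution* if $W$ is a planar $\{\mathcal F_t\}$-Brownian motion, $X$ is adapted and has the law of reflecting Brownian motion in $D$ started at $x_0$, and
$$X-W\ \text{ is constant on every time interval on which } X \text{ stays in } D. \tag{2}$$
Solutions always exist and are unique in law (Lemma 4). For Lipschitz $D$ they are exactly the solutions of (1) considered in [BB1], since those have the law of reflecting Brownian motion ([BBC], Theorem 1.1(i)).

A solution is *strong* if $X$ is adapted to the completed filtration of $W$. *Pathwise uniqueness* means that two solutions with the same $W$ coincide almost surely. We measure the roughness of $\partial D$ by the Jones numbers
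$$\beta(\xi,r)=r^{-1}\inf_{\ell}\ \sup\{\operatorname{dist}(w,\ell): w\in\partial D,\ |w-\xi|\le r\},\qquad \xi\in\partial D,$$
where $\ell$ ranges over lines. Following [BJ], we call $\partial D$ *uniformly wiggly* if $\beta(\xi,r)\ge\beta_0>0$ for all $\xi$ and all small $r$. A *quasidisc* is the image of $\mathbb D$ under a quasiconformal homeomorphism of the plane.

**Theorem 1.** *If $D$ is the von Koch snowflake, or any quasidisc with uniformly wiggly boundary, then there is no strong solution and pathwise uniqueness fails.*

Infinite length is not the obstruction. The next theorem locates the transition. We write $\asymp$ for comparability up to constants.

**Theorem 2.** *Let $\omega:(0,1)\to(0,1]$ be nondecreasing, with $\omega(\sqrt r)\le C\omega(r)$. Let $D$ be a quasidisc with $\beta(\xi,r)\asymp\omega(r)$ for all $\xi\in\partial D$ and all small $r$.*

*(i) If $\omega(r)\log\log(1/r)\to\infty$ as $r\to0$, then there is no strong solution and pathwise uniqueness fails.*

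*(ii) If $\omega(r)\log\log(1/r)\to0$ as $r\to 0$, then pathwise uniqueness holds and every solution is strong.*

At the end of the paper we construct such a domain with $\omega(r)\asymp(\log\log(1/r))^{-\gamma}$ for each $\gamma>0$. None of its boundary arcs is rectifiable. Pathwise uniqueness holds in it if $\gamma>1$ and fails if $\gamma<1$.

Both theorems follow from a criterion that applies to all Jordan domains. Write $B(w,R)$ for a closed hyperbolic ball, and put
$$b(w)=\tfrac12(1-|w|^2)\,|\varphi''(w)/\varphi'(w)|,\qquad b_R(w)=\max_{B(w,R)}b .$$

**Theorem 3.** *Let $D$ be a bounded Jordan domain and $R>0$.*

*(i) Suppose $b_R(w)\log\log\frac1{1-|w|}\to\infty$ as $|w|\to1$, uniformly in a neighborhood of some point of $\partial\mathbb D$. Then there is no strong solution.*

*(ii) Suppose $b(w)\log\log\frac1{1-|w|}\to0$ uniformly as $|w|\to1$. Suppose also that $b_R(w)\ge(\log\frac1{1-|w|})^{-M}$ for some $M\ge1$ and all $|w|$ close to $1$. Then pathwise uniqueness holds.*

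Pathwise uniqueness for (1) is classical in convex domains [T] and in smooth ones [LS]. It was proved in [BBC] for planar Lipschitz domains with constant less than one, and Bass and Burdzy [BB1] found a short proof that also covers constant one. They later treated $C^{1+\gamma}$ domains with $\gamma>1/2$ in higher dimensions [BB2], and proved non-uniqueness for certain oblique reflections in a quadrant [BB3]. All of these domains have rectifiable boundaries. Burdzy, Chen and Jones [BCJ] pointed out the difficulty of defining two reflecting Brownian motions driven by the same noise in an arbitrary domain. Theorem 1 shows that in the snowflake the noise does not determine even one.

Because of its lower bound on $b_R$, Theorem 3(ii) does not contain the theorem of [BB1]. We do not settle the borderline case $\omega(r)\asymp1/\log\log(1/r)$.

We work in half-plane *charts* $f(z)=\varphi\big(\eta\frac{i-z}{i+z}\big)$, where $|\eta|=1$ and $z=x+iy$ lies in the upper half-plane $\mathbb H$. Thus $f(i)=x_0$ and $f(0)=\varphi(\eta)$. If $|z|\le1$ and $w$ is the corresponding point of $\mathbb D$, then $1-|w|\asymp y$ and
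$$y\,|f''(z)/f'(z)|=b(w)+O(y). \tag{3}$$

**Lemma 4.** *Solutions exist, and all have the same joint law. A strong solution exists if and only if pathwise uniqueness holds, whether or not the two solutions compared are required to share a filtration. In every chart, $Z=f^{-1}(X)$ satisfies*
$$dZ_t=dW_t/f'(Z_t)+i\,dL_t \tag{4}$$
*as long as it stays bounded. Here $L$ is continuous and nondecreasing, and increases only when $Z\in\mathbb R$.*

**Proof.** Let $B$ be the Brownian motion driving $U$. The clock $\alpha_s=\int_0^s|\varphi'(U_t)|^2dt$ is finite because $D$ has finite area, and it increases strictly to infinity. Set $X_{\alpha_s}=\varphi(U_s)$ and $W_{\alpha_s}=\int_0^s\varphi'(U)\,dB$. By Lévy's theorem $W$ is a Brownian motion, and Itô's formula gives (2) and (4).

For an arbitrary solution, consider the successive time intervals that begin when $\operatorname{dist}(X,\partial D)\ge\delta$ and end at the next visit to $\partial D$. The integral of their indicator against $dW$ is a sum of increments of $X$, by (2). It tends to $W$ as $\delta\to0$, because $X$ spends zero time on $\partial D$. So $W$ is a fixed functional of $X$, the joint law is unique, and (4) holds for every solution.

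If one solution has the form $X=\Phi(W)$, it follows that all do, with the same $\Phi$. Conversely, uniqueness within a common filtration yields a strong solution by the Yamada–Watanabe argument ([RY], Theorem IX.1.7). $\square$

We next collect the estimates that both parts of Theorem 3 use. Let $\varrho$ be the hyperbolic distance for the metric $|dz|/y$, and let $d(z)=y|f'(z)|$. The Koebe theorems ([P], Chapter 1) give
$$|\log f'(z)-\log f'(w)|\le3\varrho(z,w),\qquad |\log d(z)-\log d(w)|\le4\varrho(z,w). \tag{5}$$
They also show that for $|p|\le d(z)/4$ we have $f(z)+p\in D$ and
$$f^{-1}(f(z)+p)=z+\frac p{f'(z)}\big(1+O(|p|/d(z))\big). \tag{6}$$

Let $S$ be a stopping time with $Z_S=z\in\mathbb H$, and let $T$ be the next time $Z$ hits the boundary of $B(z,H+1)$. If $\psi\ge0$ is continuous and subharmonic on that ball, Harnack's inequality for its least harmonic majorant gives
$$\mathbf E[\psi(Z_T)\mid\mathcal F_S]\ge ce^{-CH}\max_{B(z,H)}\psi. \tag{7}$$

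Now let $(X,W)$ and $(\tilde X,\tilde W)$ be solutions in one filtration, with $d\tilde W=\pm dW$ for a predictable sign. We write
$$y=\operatorname{Im}Z,\quad \tilde y=\operatorname{Im}\tilde Z,\quad \zeta=Z-\tilde Z=u+iv,\quad r=|\zeta|,\quad q=\langle u\rangle .$$
By (4), $u$ is a local martingale, $\langle v\rangle=q$, and $\langle u,v\rangle=0$. Hence for smooth $\psi$,
$$d\psi(\zeta)=d(\text{local martingale})+\tfrac12\Delta\psi\,dq+\psi_v\,(dL-d\tilde L). \tag{8}$$
We have $v\le0$ when $L$ increases and $v\ge0$ when $\tilde L$ increases. So the last term is nonpositive if $\psi$ is a nondecreasing function of $|v|$ for each $u$. Since $y-L$ is a local martingale, the expectation of $L$ at a stopping time is at most any bound for $y$ up to that time.

Finally, suppose that $Z_S=z$, that $r_S=\delta\operatorname{Im}z$ with $\delta e^{4H}$ small, and that $d\tilde W=dW$ on $[S,T]$. Put $p=\tilde X_S-X_S$, so that $|p/f'(z)|\asymp r_S$. By (2), (5) and (6), on $[S,T]$ we have $\tilde X=X+p\in D$ and $\zeta=G(Z)$. Here $G$ is holomorphic on $B(z,H+1)$, and
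$$G(w)=w-f^{-1}(f(w)+p)=-\frac p{f'(w)}\big(1+O(\delta e^{4H})\big). \tag{9}$$

**Proof of Theorem 3(i).** We suppose that $X=\Phi(W)$ is a strong solution and perturb $W$ slightly. The twisting of $\arg f'$ will force $u$ to change sign so often that the two solutions cannot stay close.

Use the chart in which $0$ corresponds to the point in the hypothesis. For small $y$ let $k=k(y)=\log(1/y)$ and $H=H(y)=c_0\log k$, where $c_0>0$ is a small absolute constant. The ball $B(z,H+1)$ has Euclidean diameter $o(\sqrt y)$, and $\log k$ changes by a factor $1+o(1)$ over it.

*Step 1. There is $\delta_0\in(0,1)$ such that, if $|x|\le\delta_0$ and $y$ is small, $\theta=\arg f'$ takes every value modulo $2\pi$ on $B(z,H)$.*

If $\theta\le\theta(w)+s$ on $B(w,R+1)$, then Harnack's inequality gives $\operatorname{Im}z'\,|\nabla\theta(z')|\le C_Rs$ for $z'\in B(w,R)$. Now $|\nabla\theta|=|f''/f'|$. By (3) and the hypothesis, from any $w\in B(z,H)$ we can therefore increase $\theta$ by $s(y)$ in a step of hyperbolic length at most $R+1$, where $s(y)\log k\to\infty$. So $o(\log k)$ steps from $z$ increase $\theta$ by $2\pi$.

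*Step 2. Construction of the perturbation.* Let $\tau_0$ be the exit time of $Z$ from $\{|x|<\delta_0,\ 0\le y<2\}$. Since $Z_0=i$, we have $\mathbf EL_{\tau_0}>0$. Fix a small $y_1>0$ and then $h\in(0,y_1)$. In what follows, $o(1)$ refers to $y_1\to0$ and is uniform in $h$. Put
$$\Psi(r)=\max\{h,\ r(\log(1/r))^{1/4}\}.$$
For $r<1/e$ we have $\Psi(r)\ge r$, and $\Psi(r)$ is a nondecreasing convex function of $\log r$. In particular $\Psi(|\zeta|)$ is subharmonic.

We construct $\tilde W$ and $\tilde X=\Phi(\tilde W)$ together with a sequence of time intervals $[S_n,T_n]$, called *trials*. Let
$$\tau_1=\tau_0\wedge\inf\{t:\Psi(r_t)\ge y_1\},\qquad T_0=0.$$
A trial starts at the first time $S_n\ge T_{n-1}$ at which $y=\Psi(r)$, provided this happens before $\tau_1$. There are two kinds.

- If $y_{S_n}>h$, the trial ends when $Z$ hits the boundary of $B(Z_{S_n},H(y_{S_n})+1)$.
- If $y_{S_n}=h$, it ends when $Z$ hits the boundary of $B(Z_{S_n},\kappa)$, where $\kappa$ is a small absolute constant.

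We take $d\tilde W=-dW$ during trials of the second kind, and $d\tilde W=dW$ at all other times. The definition is not circular. Since $\Phi$ is nonanticipating, changing the noise after $S_n$ does not change $\tilde X$ before $S_n$, so the trials can be defined one at a time. Each trial moves $Z$ by at least $ch$, so there are finitely many. By Lévy's theorem $\tilde W$ is a Brownian motion, and hence $(\tilde X,\tilde W)$ is a solution.

Let $\tau$ be the later of $\tau_1$ and the end of the last trial.

*Step 3. During a trial $[S,T]$ both processes stay in $D$, we have $r,y\le\sqrt{y_S}$, and*
$$\mathbf E\big[\,|u_T|-|u_S|\ \big|\ \mathcal F_S\big]\ge y_S\,k(y_S)^{-1/3}. \tag{10}$$

Write $z=Z_S$ and $k=k(y_S)$. In a trial of the first kind, $r_S\asymp y_Sk^{-1/4}$. If $c_0$ is small, (9) applies with relative error $O(k^{4c_0-1/4})=o(1)$, and this gives the first two assertions. By Step 1 and (5), there are points $w_+,w_-\in B(z,H)$ with
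$$\pm\operatorname{Re}G(w_\pm)\ge c\,r_Se^{-3H}.$$
As $u$ is a bounded martingale during the trial, the left side of (10) equals $2\mathbf E[u_T^-\mid\mathcal F_S]$ if $u_S\ge0$, and $2\mathbf E[u_T^+\mid\mathcal F_S]$ otherwise. By (7) with $\psi=(\operatorname{Re}G)^\mp$, it is at least $c\,y_Sk^{-1/4-Cc_0}$. This proves (10) if $c_0$ and $y_1$ are small.

In a trial of the second kind, $r_S=o(h)$ and $X+\tilde X$ is constant. By (6), $\tilde X$ stays in $D$ and $\zeta=G(Z)$, where now
$$G(w)=w-f^{-1}\big(X_S+\tilde X_S-f(w)\big)=2(w-z)+O(\kappa^2h)+o(h).$$
Thus $|G|\le h$ and $\pm\operatorname{Re}G(z\pm\kappa h/2)\ge\kappa h/2$. Harnack's inequality, used as before, bounds the left side of (10) below by $ch$.

In particular, on $[0,\tau]$ we have $r\le\sqrt{y_1}$ and $y,\tilde y\le3$. Therefore $\mathbf E(L_\tau+\tilde L_\tau)\le6$.

*Step 4. An upper bound for the trials.* Let
$$F(\zeta)=-\operatorname{Re}\big[(|u|+iv)\log(|u|+iv)\big]=|u|\log(1/r)+v\arg(|u|+iv).$$
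This function is continuous, it is harmonic off the imaginary axis, and $|F_v|\le\pi/2$. Its distributional Laplacian is $2(\log(1/|v|)-1)$ times length on that axis. Hence, for $\lambda\ge0$, the function $F-\lambda|u|$ is subharmonic on $\{r<e^{-1-\lambda}\}$.

Take $\lambda=0$, mollify, and apply (8). This shows that $F(\zeta)+\frac\pi2(L+\tilde L)$ is a submartingale on $[0,\tau]$. During a trial the local times are constant and we may take $\lambda=\frac12k(y_S)-2$. So (10) gives
$$\mathbf E[F(\zeta_T)-F(\zeta_S)\mid\mathcal F_S]\ge y_Sk(y_S)^{1/2}.$$
Add the expected increments of the submartingale over the trials and over the intervals between them. We obtain $\mathbf E\sum_ny_{S_n}k(y_{S_n})^{1/2}\le C$. Since $y_{S_n}\le y_1$,
$$\mathbf E\sum_n y_{S_n}\le Ck(y_1)^{-1/2}. \tag{11}$$

*Step 5. A lower bound for the trials.* Let $m=\min\{y,\Psi(r)\}$. Between trials $y-\Psi(r)$ has constant sign. If it is negative, then $m-L=y-L$ is a local martingale. If it is positive, then $y>r$, so both processes are in $D$; then $L$ is constant and $m=\Psi(r)$ is a submartingale. During the $n$th trial $L$ is constant and $m$ decreases by at most $m_{S_n}=y_{S_n}$.

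Since $m_\tau\le\sqrt{y_1}$, these facts and (11) give
$$\mathbf EL_\tau\le\mathbf Em_\tau+\mathbf E\sum_ny_{S_n}\le\sqrt{y_1}+Ck(y_1)^{-1/2}. \tag{12}$$

*Step 6. The contradiction.* Keep $y_1$ fixed and let $h\to0$. The noise is reversed only when $|\operatorname{Re}Z|\le2$ and $0<y\le2h$. The expected time spent there in any bounded time interval tends to zero, so $\tilde W\to W$ locally uniformly in probability.

Each $\tilde W$ has the Wiener law, so Lusin's theorem implies $\Phi(\tilde W)\to\Phi(W)$ in the same sense. Hence $\sup_{t\le\tau_0}r_t\to0$ in probability and $\mathbf P(\tau_1=\tau_0)\to1$. Now (12) yields
$$0<\mathbf EL_{\tau_0}\le\sqrt{y_1}+Ck(y_1)^{-1/2}.$$
This is false for small $y_1$. $\square$

**Proof of Theorem 3(ii).** Let $X$ and $\tilde X$ be solutions with the same filtration and the same $W$. Suppose that $\sigma=\inf\{t:X_t\ne\tilde X_t\}$ is finite with positive probability. On that event $X_\sigma=\tilde X_\sigma\in\partial D$, by (2).

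Fix a small $\rho_0$. Finitely many arcs $f((-\rho_0/2,\rho_0/2))$ cover $\partial D$. After conditioning on an event in $\mathcal F_\sigma$ and shifting time, we may therefore assume that $Z_0=\tilde Z_0\in(-\rho_0/2,\rho_0/2)$. Let $\tau$ be the minimum of $1$ and the first time $|Z|$ or $|\tilde Z|$ reaches $\rho_0$. We will prove that $\zeta=0$ on $[0,\tau]$, which contradicts the definition of $\sigma$.

Constants below do not depend on $\rho_0$, and $o(1)$ refers to $\rho_0\to0$. Put $A=3M+3$, $a=1/f'(Z)$ and $\tilde a=1/f'(\tilde Z)$, so that $dq=|a-\tilde a|^2dt$.

*Step 1. The vector $\zeta$ is rarely far from horizontal:*
$$\mathbf E\int_0^\tau\mathbf 1_{\{|v|>r/2\}}\frac{dq}r\le C\,\mathbf E\int_0^\tau\mathbf 1_{\{r>0,\ |v|\le r/3\}}\Big(\log\frac1{2r}\Big)^{-A}(dL+d\tilde L). \tag{13}$$

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1/9]$ and to $0$ on $[1/4,\infty)$. Define a concave function $g$ by $g(0)=0$ and $g'(t)=1/(4(1+\sqrt t))$. For $0<\nu<\rho_0$ set
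$$\hat r=(r^2+\nu^2)^{1/2},\qquad s=\hat r+y+\tilde y,\qquad\lambda=A\log\log(1/s),$$
$$\Gamma=1+g(y/\hat r)+g(\tilde y/\hat r),\qquad V=\hat r\,\Gamma\,\exp\big(-\lambda\chi(v^2/\hat r^2)\big).$$
We regard $V$ as a function of the four variables $u,v,y,\tilde y$. Itô's formula applies although $g''$ is unbounded at $0$: replace $g(t)$ by $g(t+t_0)$ and let $t_0\to0$, noting that the singular terms have one sign.

We first compare $a$ with $\tilde a$. The geodesic from $Z$ to $\tilde Z$ stays in $\{|z|\le\rho_0\}$ and below height $s$. By (3) and the upper bound on $b$,
$$|\log(a/\tilde a)|\le\epsilon\,\varrho(Z,\tilde Z),\qquad\text{where }\ \epsilon\lambda=o(1).$$
Suppose that $y\le\tilde y$. Then $\varrho=\varrho(Z,\tilde Z)\le2\log(1+r/y)$ and $|a-\tilde a|\le|a|\,\epsilon\varrho e^{\epsilon\varrho}$. Since $|y-\tilde y|\le r$, we have $s\asymp\hat r+y\asymp\hat r+\tilde y$. Treating the cases $\hat r\le y$ and $\hat r>y$ separately, we find $\varrho e^{\epsilon\varrho}\le C(\hat r/s)(s/y)^{1/4}$. By symmetry, in all cases
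$$\frac{|a-\tilde a|^2}{\hat r^2}\le C\epsilon^2\Theta,\qquad\text{where }\ \Theta=\frac{|a|^2(s/y)^{1/2}+|\tilde a|^2(s/\tilde y)^{1/2}}{s^2}. \tag{14}$$

Next we differentiate $V$. We use $\Gamma\asymp(s/\hat r)^{1/2}$, $\lambda'(s)=o(1/s)$, $\lambda''(s)=o(1/s^2)$, and
$$t|g''(t)|\le g'(t),\qquad -g''(t)\asymp t^{-1/2}(1+t)^{-1}.$$
These give
$$V_{yy}\le-\frac{cV}{y^{1/2}s^{3/2}},\qquad|V_{y\tilde y}|=\frac{o(1)V}{s^2},\qquad|\nabla_\zeta V_y|\le\frac{C\lambda V}{\hat rs},\qquad|\nabla^2_\zeta V|\le\frac{C\lambda^2V}{\hat r^2},$$
and the same bounds with $y$ and $\tilde y$ exchanged. By (14), the second order terms in Itô's formula add up to at most
$$V\Theta\big(-c+o(1)+C\epsilon\lambda+C\epsilon^2\lambda^2\big)\,dt\le-c'\,V\,\frac{dq}{\hat r^2}.$$
Where $|v|\ge\hat r/2$ we have $V\ge\hat r$, so there this is at most $-c'\,dq/\hat r$.

The coefficient of $dL$ is $(\partial_y-\partial_{|v|})V$, evaluated at $y=0$ and $\tilde y=|v|$. Concavity of $g$ gives $\partial_{\hat r}(\hat r\Gamma)\ge1$, while $\partial_y(\hat r\Gamma)=1/4$ at $y=0$. The derivative of $\chi$ contributes a nonpositive term. Since $s\le2\hat r$ here, the derivative of $\lambda$ contributes $o(1)e^{-\lambda\chi}$. So the coefficient is at most
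$$e^{-\lambda\chi}\big(\tfrac14+o(1)-|v|/\hat r\big).$$
This is nonpositive if $|v|\ge\hat r/3$. Otherwise $\chi=1$, and it is at most $e^{-\lambda}\le(\log(1/(2\hat r)))^{-A}$. The same holds for $d\tilde L$.

Now $V\ge0$ and $V_0\le\nu$. Localize, take expectations, and let $\nu\to0$. Fatou's lemma on the left and dominated convergence on the right give (13).

*Step 2. We have*
$$\mathbf E|u_\tau|\le C\,\mathbf E\int_0^\tau\mathbf 1_{\{|v|>r/2\}}\frac{dq}r. \tag{15}$$

Apply (8) to $\hat r$, whose Laplacian is at least $1/\hat r$ and whose gradient has length at most $1$. Letting $\nu\to0$ gives
$$\mathbf E\int_0^\tau\mathbf 1_{\{r>0\}}\frac{dq}r<\infty. \tag{16}$$
Let $N(\zeta)^2=u^2+v^2\big(1-\chi(v^2/(4r^2))\big)$. Then $N$ is homogeneous of degree one, smooth and positive away from $0$, and nondecreasing in $|v|$. Also $N\ge|u|$, with equality when $|v|\le r/2$.

Let $\psi_\nu$ be a smooth convex function that vanishes on $[0,\nu]$, has slope $1$ on $[2\nu,\infty)$, and satisfies $\psi_\nu''\le C/\nu$. By (8),
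$$\mathbf E\psi_\nu(N(\zeta_\tau))\le C\,\mathbf E\int_0^\tau\big(\mathbf 1_{\{|v|>r/2\}}+\mathbf 1_{\{0<r\le C\nu\}}\big)\frac{dq}r .$$
Let $\nu\to0$ and use (16) to obtain (15).

*Step 3. If $\rho=2^{-j}\le2\rho_0$, then*
$$\mathbf E\int_0^\tau\mathbf 1_{\{\rho\le|u|\le2\rho,\ |v|\le|u|\}}(dL+d\tilde L)\le Cj^{3M+1}\,\mathbf E|u_\tau|. \tag{17}$$

By symmetry it is enough to treat $L$. Put $K=j^{M+1}$. Start a trial at the first time $S<\tau$, after the end of the previous trial, at which
$$y=0,\qquad\rho\le|u|\le2\rho,\qquad|v|\le2\rho.$$
Its first stage ends at the first time $T'$ at which $|u|\notin(\rho/2,3\rho)$, or $|v|=3\rho$, or $|Z-Z_S|=K\rho$. If $|Z_{T'}-Z_S|=K\rho$ and $y_{T'}\ge K\rho/2$, there is a second stage, lasting until the time $T$ at which $Z$ hits the boundary of $B(Z_{T'},R+2)$. Otherwise $T=T'$. The last trial is completed even if it runs past $\tau$.

The trials cover all the local time $dL$ counted in (17). Each satisfies $\mathbf E[L_T-L_S\mid\mathcal F_S]\le K\rho$, and by (9) we have $|u|\le C\rho$ throughout. We claim that
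$$\mathbf E[q_T-q_S\mid\mathcal F_S]\ge c\rho^2j^{-2M}. \tag{18}$$

In its own clock $Z$ is reflecting Brownian motion in $\mathbb H$. It leaves the half-disc $\{|z-Z_S|<K\rho\}$ at height at least $K\rho/2$ with probability $2/3$. So with conditional probability at least $2/3$, either $u$ or $v$ ends the first stage, or there is a second stage.

In the former case,
$$(u_{T'}-u_S)^2+\big((|v_{T'}|-2\rho)^+\big)^2\ge\rho^2/4.$$
By (8), the conditional expectation of the left side is at most $2\mathbf E[q_{T'}-q_S\mid\mathcal F_S]$.

In the latter case put $z=Z_{T'}$. Then (9) holds on $B(z,R+2)$ with relative error $O(1/K)$, and $|p/f'(z)|\asymp\rho$. The lower bound on $b_R$, together with (3) and Cauchy's estimate, gives a point $w\in B(z,R+1)$ with $|f'(z)/f'(w)-1|\ge cj^{-M}$. Since $1/K=o(j^{-M})$, we get $|G(w)-G(z)|\ge c\rho j^{-M}$. By (7),
$$\mathbf E[q_T-q_{T'}\mid\mathcal F_{T'}]=\tfrac12\mathbf E\big[|G(Z_T)-G(z)|^2\mid\mathcal F_{T'}\big]\ge c\rho^2j^{-2M}.$$
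The two cases together prove (18).

Let $n$ be the number of trials. The part of the last trial after $\tau$ adds at most $C\rho^2$ to $q$ in conditional expectation, because $|u|\le C\rho$ there. Thus
$$c\rho^2j^{-2M}\,\mathbf En\le\mathbf E\int_0^\tau\mathbf 1_{\{|u|\le C\rho\}}\,dq+C\rho^2\,\mathbf P\Big(\sup_{t\le\tau}|u_t|\ge\rho\Big).$$
Both terms on the right are at most $C\rho\,\mathbf E|u_\tau|$. For the first, apply Itô's formula to the even convex function that vanishes at $0$ and has second derivative $\mathbf 1_{[-C\rho,C\rho]}$. For the second, use Doob's inequality. Multiplying the resulting bound for $\mathbf En$ by $K\rho$ gives (17).

*Step 4. Conclusion.* If $|v|\le r/3$ and $|u|\asymp2^{-j}$, the weight in (13) is at most $Cj^{-A}$. Combining (15), (13) and (17),
$$\mathbf E|u_\tau|\le C\sum_{j:\,2^{-j}\le2\rho_0}j^{-2}\ \mathbf E|u_\tau|.$$
For small $\rho_0$ this forces $\mathbf E|u_\tau|=0$. So the bounded martingale $u$ vanishes on $[0,\tau]$, and so does $q$. By (8), $v^2$ is then nonincreasing, and hence $v=0$ as well. $\square$

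It remains to translate the hypotheses on $b$ into geometry.

**Lemma 5.** *Let $D$ be a quasidisc and let $\omega:(0,1)\to(0,1]$ be nondecreasing with $\omega(\sqrt r)\le C\omega(r)$. Then $\beta(\xi,r)\asymp\omega(r)$ for all $\xi$ and small $r$ if and only if, for some $R$, $b_R(w)\asymp\omega(1-|w|)$ for all $|w|$ close to $1$.*

**Proof.** Iterating the assumption on $\omega$ gives $\omega(r)\ge(\log(1/r))^{-M}$ for some $M$ and all small $r$. So the error in (3) is negligible. The map $\varphi$ extends quasiconformally to the plane ([P], Chapter 5). In particular, in every chart $y^C\le d(iy)\le y^c$ for small $y$, whence $\omega(d(iy))\asymp\omega(y)$.

Take charts $f_n$ and heights $y_n\to0$. Let $w_n\in\mathbb D$ correspond to $iy_n$, and put
$$\xi_n=f_n(0),\qquad d_n=y_n|f_n'(iy_n)|,\qquad F_n(z)=\frac{f_n(y_nz)-\xi_n}{y_nf_n'(iy_n)}.$$
Suppose $\epsilon_n$ is a bounded positive sequence and $C_0$ is a constant such that, for each $T$ and all large $n$,
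$$\operatorname{Im}z\,|F_n''(z)/F_n'(z)|\le C_0\epsilon_n,\qquad z\in\mathbb H,\ |z|\le T. \tag{19}$$
We claim that $\beta(\xi_n,d_n)=O(\epsilon_n)$, and that the following are equivalent:

(a) $\beta(\xi_n,Td_n)=o(\epsilon_n)$ for every $T>0$;

(b) $F_n''/F_n'=o(\epsilon_n)$ locally uniformly in $\mathbb H$.

It suffices to argue along subsequences. By compactness of normalized quasiconformal maps, we may assume that $F_n$ converges uniformly on the sphere to a homeomorphism $F$ fixing $0$ and $\infty$. If $\epsilon_n$ is bounded below, then (a) says that $F(\mathbb R)$ is a line and (b) says that $F$ is affine on $\mathbb H$. These are equivalent.

If $\epsilon_n\to0$, then $F$ is the identity on $\overline{\mathbb H}$. Write $F_n(z)=z+\epsilon_nG_n(z)$. Integrating (19) from $i$ gives $|G_n'(z)|\le C_T(\operatorname{Im}z)^{-1/2}$ for $|z|\le T$. So we may assume that $G_n\to G$ locally uniformly on $\overline{\mathbb H}$, where $\operatorname{Im}z\,|G''(z)|\le C_0$. Near $0$ the rescaled boundary is the curve $x+\epsilon_nG_n(x)$, and therefore
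$$\frac{\beta(\xi_n,Td_n)}{\epsilon_n}\to\frac1T\inf_{\ell\text{ affine}}\ \sup_{|x|\le T}|\operatorname{Im}G(x)-\ell(x)|.$$
Thus $\beta(\xi_n,d_n)=O(\epsilon_n)$. Moreover (a) says that $\operatorname{Im}G$ is affine on $\mathbb R$, and (b) says that $G''=0$.

Clearly (b) implies (a). If (a) holds, then by reflection $G''$ is entire with $|G''(z)|\le C_0/|\operatorname{Im}z|$. Then $|(z^2-T^2)G''(z)|\le2C_0T$ on $|z|=T$, and the maximum principle with $T\to\infty$ gives $G''=0$. The claim is proved.

Suppose now that $\beta\le C\omega$, and let $e(t)=\sup_{1-|w|\le t}b(w)$. We show that there is $N\ge2$ with
$$e(t)\le N\omega(t)+\tfrac12e(Nt),\qquad t\le N^{-2}. \tag{20}$$
Otherwise, choose $t_n\le n^{-2}$ violating (20) with $N=n$. Put $\epsilon_n=e(t_n)$, and choose $w_n$ with $1-|w_n|\le t_n$ and $b(w_n)\ge\epsilon_n/2$. Then (19) and (a) hold but (b) fails, a contradiction. Iterating (20) up to scale $\sqrt t$ gives $e(t)\le C\omega(\sqrt t)+Ct^c\le C\omega(t)$.

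So under either condition of the lemma we have $b(w)\le C\omega(1-|w|)$, and (19) holds with $\epsilon_n=\omega(y_n)$ for every sequence. Every pair $(\xi,r)$ with $r$ small has the form $(f(0),d(iy))$, so the claim gives $\beta\le C\omega$. It remains to compare the lower bounds.

If the lower bound for $b_R$ fails for every $R$, some sequence satisfies (b). It then satisfies (a), so the lower bound for $\beta$ fails. Conversely, suppose $\beta(\xi_n,r_n)=o(\omega(r_n))$ with $r_n\to0$. Choose $y_n$ with $d_n=r_n/T_n$, where $T_n\to\infty$ slowly enough. Then (a) holds, because $\beta(\xi_n,Td_n)\le(T_n/T)\beta(\xi_n,r_n)$ for large $n$. Hence (b) holds, and the lower bound for $b_R$ fails for every $R$. $\square$

**Proof of Theorems 1 and 2.** Theorem 2 follows from Lemma 5, Theorem 3 and Lemma 4. The lower bound needed in Theorem 3(ii) was noted at the start of the last proof.

Since $\beta\le1$, the assertion of Theorem 1 about quasidiscs is the case $\omega\equiv1$. The von Koch snowflake is well known to be a quasidisc. Every small disc of radius $r$ centered on its boundary contains a similar copy of one of its sides, of diameter at least $cr$. So the boundary is uniformly wiggly. $\square$

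**Example.** Fix $\gamma>0$, let $a_k=(\log k)^{-\gamma}$ and $n_k=100^k$, and define $\varphi$ by
$$\log\varphi'(w)=\sum_{k\ge k_0}a_kw^{n_k}.$$
Differentiating term by term gives $b\le Ca_{k_0}$ everywhere, and $b(w)\le Ca_k$ when $1-|w|\le1/n_k$. For large $k_0$, Becker's criterion ([P], Chapters 1 and 5) shows that $\varphi$ is univalent and that $D=\varphi(\mathbb D)$ is a quasidisc.

On the circle $|w|=e^{-1/n_k}$, the $k$th term of $w\varphi''/\varphi'$ has modulus $a_kn_k/e$, while the others add up to at most $a_kn_k/40$. So $b\ge ca_k$ there. Consecutive circles are at hyperbolic distance less than $6$, and hence
$$b_3(w)\asymp\Big(\log\log\frac1{1-|w|}\Big)^{-\gamma}.$$
By Lemma 5, $\beta(\xi,r)\asymp(\log\log(1/r))^{-\gamma}$.

Since $\sum a_k^2=\infty$, the lacunary series has a finite radial limit almost nowhere ([Z], Chapter V). By McMillan's theorem ([P], Chapter 6), almost every boundary point with respect to harmonic measure is a twist point. In particular no boundary arc is rectifiable, and the normal vector in (1) exists almost nowhere. For $\gamma>1$, reflecting Brownian motion in $D$ is nevertheless determined by $W$.

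The use of harmonic coordinates in which the tangential components of a solution are martingales follows [BB2]. Step 2 of the uniqueness proof adapts the one-dimensional arguments of Yamada and Watanabe [YW] and Le Gall [LG]. Ruling out strong solutions by a perturbation whose effect does not vanish is in the spirit of Barlow [Ba], Tsirelson [Ts], and Section 4 of [BB2]. Comparisons between $b$ and the flatness of the boundary go back to Pommerenke and Warschawski [PW].

## REFERENCES

[Ba] M.T. Barlow, One-dimensional stochastic differential equations with no strong solution. *J. London Math. Soc.* **26** (1982) 335–347.

[BB1] R. Bass and K. Burdzy, Pathwise uniqueness for reflecting Brownian motion in certain planar Lipschitz domains. *Electron. Comm. Probab.* **11** (2006) 178–181; arXiv:math/0510473.

[BB2] R. Bass and K. Burdzy, On pathwise uniqueness for reflecting Brownian motion in $C^{1+\gamma}$ domains. *Ann. Probab.* **36** (2008) 2311–2331.

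[BB3] R. Bass and K. Burdzy, Pathwise non-uniqueness for Brownian motion in a quadrant with oblique reflection. arXiv:2405.06144.

[BBC] R. Bass, K. Burdzy and Z.-Q. Chen, Uniqueness for reflecting Brownian motion in lip domains. *Ann. Inst. H. Poincaré* **41** (2005) 197–235.

[BJ] C.J. Bishop and P.W. Jones, Wiggly sets and limit sets. *Ark. Mat.* **35** (1997) 201–224.

[BCJ] K. Burdzy, Z.-Q. Chen and P. Jones, Synchronous couplings of reflected Brownian motions in smooth domains. *Illinois J. Math.* **50** (2006) 189–268.

[BCMR] K. Burdzy, Z.-Q. Chen, D. Marshall and K. Ramanan, Obliquely reflected Brownian motion in nonsmooth planar domains. *Ann. Probab.* **45** (2017) 2971–3037.

[LG] J.-F. Le Gall, Applications du temps local aux équations différentielles stochastiques unidimensionnelles. *Séminaire de Probabilités XVII*, Springer, Berlin, 1983, 15–31.

[LS] P.-L. Lions and A.-S. Sznitman, Stochastic differential equations with reflecting boundary conditions. *Comm. Pure Appl. Math.* **37** (1984) 511–537.

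[P] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*. Springer, Berlin, 1992.

[PW] Ch. Pommerenke and S.E. Warschawski, On the quantitative boundary behavior of conformal maps. *Comment. Math. Helv.* **57** (1982) 107–129.

[RY] D. Revuz and M. Yor, *Continuous Martingales and Brownian Motion*, 3rd ed. Springer, Berlin, 1999.

[T] H. Tanaka, Stochastic differential equations with reflecting boundary condition in convex regions. *Hiroshima Math. J.* **9** (1979) 163–177.

[Ts] B. Tsirelson, Triple points: from non-Brownian filtrations to harmonic measures. *Geom. Funct. Anal.* **7** (1997) 1096–1142.

[YW] T. Yamada and S. Watanabe, On the uniqueness of solutions of stochastic differential equations. *J. Math. Kyoto Univ.* **11** (1971) 155–167.

[Z] A. Zygmund, *Trigonometric Series*, Vol. I, 2nd ed. Cambridge University Press, 1959.
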